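# Subexponential parametric complexity of totally unimodular programs and matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a totally unimodular linear program with $m$ variables and polynomially bounded integer ranges has at most $2^{O(\sqrt m\log^2 m)}$ breakpoints when its objective moves along an arbitrary real line. This matches Carstensen's 1983 lower bound up to the logarithmic factor in the exponent. With $k\le m/3$ parameters, the worst-case number of pieces is $2^{\tilde\Theta(\sqrt{km})}$. The same method gives the bound $2^{O(\sqrt n\log^2 n)}$ for parametric perfect matching in $n$-vertex graphs, and a similar bound for matroid intersection. In particular, planar shadows of the Birkhoff polytope have subexponentially many vertices. We also determine the complexity of Eppstein's parametric closure problem up to a logarithmic factor in the exponent.

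## 1. Introduction

How many breakpoints can the optimal cost curve of a parametric problem have? This number measures the size of an exact solution. Nemesch, Ruzika, Thielen and Wittmann [19] motivate parametric approximation by superpolynomial lower bounds for three problems: shortest paths, minimum cuts and assignments. (See also their survey [20].) For shortest paths the answer is known. For cuts in sparse graphs, for assignments, and for totally unimodular programs in general, the known lower bounds are far below the exponential upper bounds. We show that none of these problems has exponential complexity.

For a polytope $P\subseteq\mathbb R^m$, let $\sigma_k(P)$ be the maximum, over affine maps $w:\mathbb R^k\to\mathbb R^m$, of the number of vertices that are the unique minimizer of $w(\lambda)\cdot x$ for some $\lambda$. The coefficients of $w$ are arbitrary reals.

The function $\lambda\mapsto\min_{x\in P}w(\lambda)\cdot x$ has at most $\sigma_k(P)$ affine pieces. To see this, choose an interior point of each piece. The optimal faces at these points are disjoint, and a small generic change of $w(0)$ selects one vertex in each. It follows that every projection of $P$ to $\mathbb R^{k+1}$ has at most $2\sigma_k(P)$ vertices.

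### Previous results

- General linear programs can have exponentially many breakpoints (Murty [18]). So can 0/1-polytopes [15] and network flows with exponentially large capacities (Zadeh [25]).
- For shortest paths the answer is $n^{\Theta(\log n)}$ (Gusfield [12], Carstensen [4], Mulmuley and Shah [17]).
- Carstensen [3] gave a network example with $m$ variables and $2^{\Omega(\sqrt m)}$ breakpoints; see also Mulmuley [16]. To my knowledge, no upper bound $2^{o(m)}$ was known for totally unimodular 0/1-programs with $m$ variables, or for minimum cuts with $m$ arcs.
- For the Birkhoff polytope of $n\times n$ doubly stochastic matrices, the best bounds I know are $2^{\Omega(\log^2n)}\le\sigma_1\le 2^{O(n)}$. Hrubeš and Yehudayoff [13] pose this gap as an open problem.
- Eppstein [9] bounded the parametric closure problem for several classes of partial orders. For general orders he asked for any nonlinear lower bound or nontrivial upper bound.

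### New results

Logarithms are to base 2, all implied constants are absolute, and $m,n,r\ge2$.

**Theorem 1.** Let $P=\{x\in\mathbb R^m: Ax=b,\ 0\le x\le u\}$, where $A$ is totally unimodular, $b$ and $u$ are integral, and all $u_e\le U$ for an integer $U\ge1$. Then
$$\log\sigma_k(P)=O\!\left(\sqrt{km\log(mU)}\,\log^{3/2}m\right).$$

**Theorem 2.**

(a) The perfect matching polytope of any simple graph on $n$ vertices satisfies $\log\sigma_k=O(\sqrt{kn}\,\log^2n)$.

(b) The common base polytope of two matroids of rank $r$ on $m$ elements satisfies $\log\sigma_k=O(\sqrt{kr}\,\log r\log m)$.

The *closure polytope* of a digraph on $n$ nodes is $\{x\in[0,1]^n:x_u\le x_v\text{ for all arcs }uv\}$.

**Theorem 3.** Every closure polytope satisfies $\log\sigma_k=O(\sqrt{kn}\,\log n)$. For all $k,d\ge1$, some closure polytope with $kd(d+1)$ nodes and $2kd(d-1)$ arcs has $\sigma_k\ge2^{kd}$.

After adding slack variables, the last example has the form in Theorem 1, with $U=1$ and at most $3kd^2$ variables. So for $U=1$ and $k\le m/3$, the worst-case value of $\log\sigma_k$ lies between $\Omega(\sqrt{km})$ and $O(\sqrt{km}\log^2m)$. The dependence on $U$ cannot be removed: there are flow networks with $\log U=O(m)$ and $2^{\Omega(m)}$ breakpoints [6].

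The upper bounds are the new contribution. The lower bound is a variant of Carstensen's construction, included to show tightness for every $k$. Theorem 2(a) does not follow from Theorem 1 even for bipartite graphs, which have up to $n^2/4$ edges. It rules out exponential shadows for the Birkhoff polytope, but I do not know whether it is tight.

### Method

An optimal vertex is determined by two small pieces of information, for any chosen $L$:

1. the approximate ratios between the costs of all integer vectors of length $\tilde O(L)$;
2. the values at the vertex of $\tilde O(m/L)$ suitable coordinates or linear forms, which we call *pins*.

The first has $2^{\tilde O(kL)}$ possibilities. For 0/1-polytopes, the second has $2^{\tilde O(m/L)}$. We then balance the two.

Short vectors in faces also appear in work on derandomized isolation [10, 24], and comparisons between linear forms are used in [14]. Other borrowed tools are credited where they occur. Standard facts on polyhedra and matroids can be found in [21, 22].

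## 2. The counting lemma

All polytopes in this paper have integral vertices and are described by inequalities $a\cdot x\le\beta$ with $a\in\{0,\pm1\}^m$ and $\beta\in\mathbb Z$. For matchings and matroid intersection, these are Edmonds' descriptions.

For a face $Q$, let $\operatorname{lin}Q$ be the span of the differences of its points. A vector is *$D$-short* if it is integral and has $\ell_1$-norm at most $D$. A vector is *$(D,B)$-generated in* a subspace $V$ if it equals $\sum_j\alpha_jg_j$, where the $g_j\in V$ are $D$-short and $\sum_j|\alpha_j|\le B$.

**Definition.** An *$(R,D,B)$-scheme* for $P$ is a family of at most $R$ sets of vertices, called *patterns*, with the following property. For every vertex $x$ and every chain of faces containing $x$, there is a pattern $Y\ni x$ such that
$$y-x\text{ is }(D,B)\text{-generated in }\operatorname{lin}Q$$
for every face $Q$ of the chain and every $y\in Y\cap Q$.

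The short vectors need not be feasible directions at $x$, and their coefficients may have either sign.

**Lemma 4.** If $P$ has an $(R,D,B)$-scheme, with $D$ and $B$ positive integers, then
$$\log\sigma_k(P)\le\log R+O\big(k(D\log m+\log B)\big).$$

*Proof.* Put $K=(m+1)DB+1$. Consider the affine functions
$$\lambda\mapsto w(\lambda)\cdot(Kg-ih),\qquad g,h\ D\text{-short},\quad i\in\mathbb Z,\ |i|\le K.$$
There are $F\le(2K+1)(2m+1)^{2D}$ of them. Their signs divide $\mathbb R^k$ into at most $(2F+1)^k$ cells, counting cells of all dimensions.

For each vertex $x$ that is uniquely optimal somewhere, choose such a $\lambda$ and write $w=w(\lambda)$. For $t\ge0$, let $N_t$ be the set of vertices $y$ with $w\cdot(y-x)\le t$. Let $Q_t$ be the smallest face containing $N_t$. These faces form a chain. Label $x$ by the cell of $\lambda$ and by a pattern for this chain. It suffices to show that distinct vertices receive distinct labels.

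We first claim that
$$w\cdot h\le(m+1)Dt\qquad\text{for every }D\text{-short }h\in\operatorname{lin}Q_t.\tag{1}$$
Let $p$ be the average of a maximal affinely independent subset of $N_t$. An inequality that is tight at $p$ is tight on $N_t$, hence on $Q_t$, so its normal is orthogonal to $h$. Every other inequality has slack at least $1/(m+1)$ at $p$. Therefore $p-h/((m+1)D)\in P$. This point costs at least $w\cdot x$, while $p$ costs at most $w\cdot x+t$. This proves (1).

Now suppose that $x'\ne x$, with chosen objective $w'$, has the same label as $x$. Put $t=w\cdot(x'-x)>0$. Then $x'$ lies in $Q_t$ and in the pattern of $x$. Hence $x'-x=\sum_j\alpha_jg_j$, with $D$-short $g_j\in\operatorname{lin}Q_t$ and $\sum_j|\alpha_j|\le B$.

Choose $h$ among the vectors $\pm g_j$ to maximize $w\cdot h$. Then $w\cdot h>0$, and all ratios $(w\cdot g_j)/(w\cdot h)$ lie in $[-1,1]$. Since the two cells agree, $w'\cdot h>0$ and
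$$\left|\frac{w'\cdot g_j}{w'\cdot h}-\frac{w\cdot g_j}{w\cdot h}\right|\le\frac1K\qquad\text{for all }j.$$
Using (1), we obtain
$$\frac{w'\cdot(x'-x)}{w'\cdot h}\ \ge\ \frac t{w\cdot h}-\frac BK\ \ge\ \frac1{(m+1)D}-\frac BK\ >\ 0.$$
This contradicts the optimality of $x'$ for $w'$. ∎

It remains to construct schemes. Throughout, $L$ is a positive integer chosen at the end of each proof.

## 3. Closures: proof of Theorem 3

**Upper bound.** For a face $Q$, consider the arcs $uv$ with $y_u=y_v$ for all $y\in Q$. Call the components of the undirected graph formed by these arcs the *classes* of $Q$. The space $\operatorname{lin}Q$ is spanned by the indicator vectors of the classes that are not fixed at 0 or 1.

Fix a vertex $x$ and a chain of faces containing it. Smaller faces have coarser classes, so all classes along the chain form a laminar family. Call a class *large* if it has more than $L$ nodes. The minimal large classes are disjoint. Choosing one node from each gives a set $Z$ of at most $n/L$ nodes that meets every large class.

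Take as the pattern all vertices that agree with $x$ on $Z$. If such a vertex $y$ lies in a face $Q$ of the chain, then $y-x$ vanishes on the large classes of $Q$. It is therefore $(L,n)$-generated in $\operatorname{lin}Q$.

There are at most $(2n+1)^{n/L}$ patterns, so Lemma 4 gives
$$\log\sigma_k=O\big((n/L+kL)\log n\big).$$
For $k\le n$, take $L=\lceil\sqrt{n/k}\rceil$. For $k>n$, use $\sigma_k\le2^n$.

**Lower bound.** For $u,v\in\{0,1\}^d$, consider the objective $\sum_{j=1}^d\varepsilon^jE_j$, where
$$E_j=u_j\Big(2^{-j}+\sum_{i<j}2^{-i}(1-v_i)-\lambda\Big)+v_j\Big(\lambda-2^{-j}-\sum_{i<j}2^{-i}u_i\Big).$$
Given $\beta\in\{0,1\}^d$, set $\lambda=\sum_i\beta_i2^{-i}+2^{-d-1}$.

Suppose $(u_i,v_i)=(\beta_i,1-\beta_i)$ for all $i<j$. Then $E_j=(v_j-u_j)\eta_j$, where $\eta_j\ge2^{-d-1}$ if $\beta_j=1$ and $\eta_j\le-2^{-d-1}$ if $\beta_j=0$. A first deviation at index $j$ thus costs at least $\varepsilon^j2^{-d-1}$, while the later terms change by $O(\varepsilon^{j+1})$. For small $\varepsilon>0$, the unique minimizer is $(u,v)=(\beta,\mathbf1-\beta)$.

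Each quadratic monomial $u_jv_i$, with $i\ne j$, has a negative coefficient independent of $\lambda$. Replace it by a variable $y_{ji}$ subject to $y_{ji}\le u_j$ and $y_{ji}\le v_i$. This gives a closure problem with $d(d+1)$ nodes, $2d(d-1)$ arcs and at least $2^d$ uniquely optimal vertices. Finally, take $k$ disjoint copies with separate parameters. ∎

## 4. Ball growing and matroid intersection

We use a node-weighted form of the standard ball-growing argument [1]. The weight of a path is the total weight of its nodes.

**Lemma 5.** Let $H$ be a connected graph with node weights $\ell(v)\in\{1,\dots,L\}$ of total at most $N$, where $N\ge2$. Put $T=L\lceil\log N\rceil+1$ and $D_0=2T+L$. Then at least one of the following holds.

1. Any two nodes are joined by a path of weight at most $D_0$.
2. There are node sets $\emptyset\ne Z\subseteq S$ with $\ell(S)\le\ell(H)/2$ and $|Z|\le\ell(S)/L$, such that every node of $S$ with a neighbour outside $S$ lies in $Z$.

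*Proof.* Suppose that nodes $a,b$ violate the first alternative. Let $d(v)$ be the minimum weight of an $a$–$v$ path. For $1\le\rho\le T$, define
$$S_\rho=\{v:d(v)-\ell(v)<\rho\},\qquad Z_\rho=\{v\in S_\rho:d(v)\ge\rho\}.$$
The set $S_T$ is disjoint from the corresponding set around $b$. By symmetry, assume $\ell(S_T)\le\ell(H)/2$.

All neighbours of $S_\rho\setminus Z_\rho$ lie in $S_\rho$. Since $H$ is connected, $Z_\rho$ is nonempty. A node $v$ belongs to at most $\ell(v)$ of the sets $Z_j$, so $V_\rho:=\sum_{j\le\rho}|Z_j|\le\ell(S_\rho)$.

If $|Z_\rho|>\ell(S_\rho)/L$ for every $\rho$, then $V_\rho>(1+1/L)V_{\rho-1}$ for $\rho\ge2$. This gives $V_T>(1+1/L)^{T-1}\ge N$, a contradiction. ∎

We call $(S,Z)$ a *sparse separator*. We count pins by the usual method of charging the smaller side.

**Halving rule.** Suppose $N$ objects are partitioned into components, and the partition only gets finer over time. Suppose that every step creating $z$ pins at least halves the component size of $zL$ or more objects. Then at most $(N/L)\log N$ pins are created in total, because each object's component can be halved at most $\log N$ times.

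### Proof of Theorem 2(b)

Write $P=P_1\cap P_2$, where the $P_i$ are the two base polytopes. Let $Q$ be a face containing the common base $x$. Let $F_i$ be the smallest face of $P_i$ containing a relative interior point of $Q$. Then $\operatorname{lin}Q=\operatorname{lin}F_1\cap\operatorname{lin}F_2$.

Each $F_i$ is itself a matroid base polytope. Call the connected components of that matroid its *blocks*. The space $\operatorname{lin}F_i$ consists of the vectors that sum to zero on every block. In particular, blocks only split as $Q$ shrinks. An element that is constant on $Q$ is a singleton block on both sides. Any other element lies in two nonsingleton blocks.

Let $G_Q$ be the bipartite multigraph whose nodes are the nonsingleton blocks and whose edges are the nonconstant elements. Then $\operatorname{lin}Q$ is the space of edge vectors that sum to zero at every node. Every nonsingleton block has positive rank, so every node meets an edge of $x$.

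Define a graph $H_Q$ on the $r$ elements of $x$, with unit weights. Two elements are adjacent if they are edges of $G_Q$ that share a node or are joined by an edge of $G_Q$. As $Q$ shrinks, $H_Q$ only loses edges.

Given a chain of faces containing $x$, process it from largest to smallest, maintaining a set of pinned elements of $x$. At the face $Q$, let $Q'$ be the subface on which all current pins equal 1. While some component of $H_{Q'}$ has a sparse separator $(S,Z)$, pin the elements of $Z$ and update $Q'$. Pinned elements become isolated, so every element of $S$ has its component size at least halved. By the halving rule, at most $(r/L)\log r$ pins are created over the whole chain.

When the loop stops, Lemma 5 shows that each component of $G_{Q'}$ has diameter $O(L\log r)$. Take the fundamental cycles of a breadth-first forest, with alternating signs. They form a basis of $\operatorname{lin}Q'$ consisting of $O(L\log r)$-short vectors. The coefficients of a vector in this basis are, up to sign, its non-forest coordinates. So for each vertex $y\in Q'$, the vector $y-x$ is $(O(L\log r),m)$-generated in $\operatorname{lin}Q'\subseteq\operatorname{lin}Q$.

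Take as the pattern all common bases that contain the final set of pins. Its intersection with each $Q$ lies in the corresponding $Q'$. There are at most $(m+1)^{(r/L)\log r}$ patterns, so Lemma 4 gives
$$\log\sigma_k=O\big((r/L+kL)\log r\log m\big).$$
For $k\le r$, take $L=\lceil\sqrt{r/k}\rceil$. Otherwise use $\sigma_k\le m^r$. ∎

## 5. Perfect matchings: proof of Theorem 2(a)

The *support graph* of a face $Q$ consists of the edges used by its matchings. An odd vertex set $S$ is *tight* if every matching in $Q$ has exactly one edge in the cut $\delta(S)$. We use the standard uncrossing theorem ([7]; see also [24]).

> If $\mathcal L$ is a maximal laminar family of tight sets, then $\operatorname{lin}Q$ consists of the vectors $g$ on the support graph with $g(\delta(S))=0$ for all $S\in\mathcal L$.

A face is a product of faces over the components of its support graph, so we may apply this theorem to each component separately.

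### Choosing the pins

Fix a perfect matching $x$ and process a chain of faces containing it from largest to smallest. Pins are edges of $x$. As before, $Q'$ denotes the current face with all current pins set to 1. A pinned edge is a whole component of the support graph of $Q'$.

Apply the following two steps to components $C$ with $|C|\ge4$ for as long as possible, updating $Q'$ after each step.

**Step A.** If a tight set $S\subset C$ has $L<|S|\le|C|/2$, pin the edge of $x$ in $\delta(S)$.

All other edges of $\delta(S)$ then leave the support. So every vertex of $S$ has its component size at least halved.

If Step A does not apply to $C$, choose a maximal laminar family $\mathcal L$ among the tight subsets of $C$ of size at most $L$. This family already defines $\operatorname{lin}Q'$ on $C$. Indeed, extend it to a maximal laminar family of tight subsets of $C$. Any new member $S$ has size greater than $L$. Its complement $C\setminus S$ is tight, has size at most $L$, and is laminar with $\mathcal L$. Hence $C\setminus S\in\mathcal L$, and it defines the same cut as $S$.

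The maximal members of $\mathcal L$ partition $C$; call them *blobs*. Shrink each blob to a node whose weight is its size, and discard loops. This gives a connected multigraph $H$.

**Step B.** If $H$ has a sparse separator $(S,Z)$, pin the edge of $x$ leaving each blob of $Z$.

Afterwards, only pinned edges leave the union of the blobs in $S$. So every vertex in that union has its component size at least halved.

By the halving rule, the two steps create at most $(n/L)\log n$ pins over the whole chain.

### Generating differences

Suppose neither step applies, and let $y\in Q'$ be a matching. On components of size 2, $y$ agrees with $x$. We decompose $y-x$ on a larger component $C$. By Lemma 5, any two nodes of its graph $H$ are joined by a path of weight at most $D_0=O(L\log n)$.

For an edge $e$ of $H$ joining blobs $S,S'$, fix a matching in $Q'$ that contains $e$. Let $\hat e$ be the incidence vector of its restriction to $S\cup S'$. By tightness, this restriction is a perfect matching of $S\cup S'$. For $T\in\mathcal L$,
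$$\hat e(\delta(T))=\begin{cases}1&\text{if }T\subseteq S\cup S',\\0&\text{otherwise.}\end{cases}\tag{2}$$

For a vector $a$ on the edges of $H$, write $\hat a=\sum_ea_e\hat e$. Let $\partial a(v)$ be the sum of $a$ over the edges at the node $v$. By (2), $\partial a=0$ implies $\hat a\in\operatorname{lin}Q'$.

Both $x$ and $y$ induce perfect matchings of $H$. Let $a$ be the restriction of $y-x$ to the edges of $H$, so that $\partial a=0$. If $x$ or $y$ uses an edge $e=SS'$ of $H$, its restriction to $S\cup S'$ also satisfies (2). That restriction therefore differs from $\hat e$ by a $2L$-short vector of $\operatorname{lin}Q'$. So on $C$, the vector $y-x$ equals $\hat a$ plus at most $|C|$ such vectors.

It remains to decompose $\hat a$. Fix a root $o$ of $H$. For each node $v$, choose a path from $v$ to $o$ of weight at most $D_0$. Let $p_v$ have entries $+1,-1,\dots$ along this path, starting at $v$, and put $p_o=0$. Then $\partial p_v=\mathbf1_v\pm\mathbf1_o$. For $e=uv$, define
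$$c_e=\mathbf1_e-p_u-p_v.$$
We have $\partial c_e=2s_e\mathbf1_o$ for some $s_e\in\{0,\pm1\}$. Since $\partial a=0$,
$$a=\sum_ea_ec_e\qquad\text{and}\qquad\sum_ea_es_e=0.$$

If some edge $f$ has $s_f\ne0$, put $c'_e=c_e-s_es_fc_f$. Otherwise put $c'_e=c_e$. In both cases, $\partial c'_e=0$ and $a=\sum_ea_ec'_e$. Because $\|\hat e\|_1=(|S|+|S'|)/2$, each $\hat p_v$ is $D_0$-short. Hence each $\widehat{c'_e}$ is a $(4D_0+2L)$-short vector of $\operatorname{lin}Q'$. Also $\sum_e|a_e|\le|C|$.

Summing over components, $y-x$ is $(O(L\log n),2n)$-generated in $\operatorname{lin}Q'$. Take as the pattern all perfect matchings that contain the final set of pins. Lemma 4 gives
$$\log\sigma_k=O\big((n/L+kL)\log^2n\big).$$
For $k\le n$, take $L=\lceil\sqrt{n/k}\rceil$. Otherwise use $\sigma_k\le n^n$. ∎

## 6. Totally unimodular programs

We first treat circulations and tensions (vectors of potential differences) in graphs. We then reduce the general case to these two by Seymour's decomposition theorem.

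### 6.1 Graphs

**Lemma 6.** Let $V$ be the circulation space or the tension space of a digraph. Suppose the edges are linearly ordered and have weights in $\{1,\dots,L\}$ of total at most $N$, where $N\ge2$. Then there is a set $Z$ of $O((N/L)\log N)$ edges with the following property.

For every initial segment $J$ of the order, every $g\in V$ supported on $J\setminus Z$ can be written as $\sum_j\alpha_jg_j$ with $\sum_j|\alpha_j|\le N\|g\|_1$. Here each $g_j\in V$ is a $\{0,\pm1\}$-vector whose support lies in $J$ and has weight $O(L\log N)$.

*Proof for circulations.* Delete the edges in reverse order. Before each deletion, repeat the following for as long as possible: find a sparse separator $(S,Z')$ in the line graph of a component, delete the edges of $Z'$, and add them to $Z$.

Apply the halving rule with $\ell_e$ objects for an edge of weight $\ell_e$, treating the objects of deleted edges as singletons. It gives $|Z|\le(N/L)\log N$.

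Whenever the loop stops, every component has weighted diameter $O(L\log N)$ by Lemma 5. The fundamental cycles of shortest-path trees give the required decomposition.

*Proof for tensions.* We may assume the graph is connected, since identifying one vertex from each component does not change $V$. Requiring a tension to vanish on an edge amounts to contracting that edge. Put $\nu=\lceil\log N\rceil$ and $\Delta=L\nu$.

Contract the edges in reverse order. Before each contraction, repeat the following *step* for as long as possible. Find two vertices $u,v$ such that every cut separating them has weight greater than $\Delta$. Contract a $u$–$v$ path with the fewest edges, and add those edges to $Z$. Paths here ignore edge directions.

Whenever the loop stops, take a Gomory–Hu tree of the current graph. Each tree edge $ab$ defines a cut $\delta(S_{ab})$ of weight at most $\Delta$, where $a\in S_{ab}$. Every potential $p$ equals a constant plus $\sum_{ab}(p_a-p_b)\mathbf1_{S_{ab}}$. If $p$ has tension $g$, then $|p_a-p_b|\le\|g\|_1$. The tree has at most $N$ edges, so this gives the required decomposition.

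It remains to bound $|Z|$.

*Short paths.* Define the mass of a current vertex as the total weighted degree of the original vertices merged into it. The sum $\sum_v\min(\operatorname{mass}(v),\Delta)$ is initially at most $2N$. It never increases, and each step lowers it by at least $\Delta$. So there are at most $2N/\Delta$ steps. Steps whose paths have fewer than $20\nu$ edges therefore contribute $O(N\nu/\Delta)$ edges.

*Long paths.* We adapt the girth argument of Awerbuch, Azar and Bartal [2]. Fix $\rho\ge20\nu$, and consider the steps whose path lengths lie in $[\rho,2\rho)$. Put $s=\lfloor\rho/(20\nu)\rfloor$. Distances below count edges, and they never increase over time.

The *ball* of an endpoint $u$ of such a step consists of the edges having an end at distance less than $s$ from $u$, just before the step. It contains $s$ disjoint cuts separating the two endpoints, so its weight exceeds $s\Delta$.

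Go through the endpoints in time order. Call an endpoint a *centre* if its ball is edge-disjoint from the balls of all earlier centres. There are $c\le N/(s\Delta)$ centres. Assign each endpoint to a centre that, at the time of its step, is within distance $2s$.

Form a multigraph on the centres, with one edge for each step. Suppose it has a cycle of length $\gamma$, and consider the latest step on that cycle. At that time, the two endpoints of every other step on the cycle have already been identified. So the endpoints of the latest step are at distance at most $4s\gamma$. Hence $\gamma\ge\rho/(4s)\ge5\nu$.

A multigraph with $c$ nodes and more than $2c$ edges has a subgraph of minimum degree at least 3. It therefore has a cycle of length at most $2\log c+2\le4\nu$. So there are at most $2c$ steps in our range, and they contribute at most $4\rho c=O(N\nu/\Delta)$ edges.

Summing over the $O(\nu)$ dyadic ranges gives $|Z|=O(N\nu^2/\Delta)=O((N/L)\log N)$. ∎

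### 6.2 Facts about regular matroids

The kernel $V$ of a totally unimodular matrix is called a *regular subspace*. The minimal supports of its nonzero vectors are the circuits of a binary matroid $M(V)$. A *cycle* is a disjoint union of circuits. Cycles are closed under symmetric difference, which we write as $+$. We use the following standard facts, due to Tutte and Camion (see [21]).

- **(R1)** A vector of minimal support is a multiple of a $\{0,\pm1\}$-vector. Regularity is preserved by coordinate projection, and by restriction to the vectors supported on a given set.
- **(R2)** The cycles of $M(V)$ are exactly the reductions modulo 2 of the integral vectors of $V$. Every integral vector in a coordinate projection of $V$ lifts to an integral vector of $V$.
- **(R3)** The matroid $M(V)$ determines $V$ up to negating coordinates. So if $M(V)$ is graphic or cographic, then $V$ is the circulation or tension space of a digraph.

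The *sum* of two binary matroids has as its ground set the symmetric difference of their ground sets. Its cycles are the sets $Y'+Y''$ contained in that ground set, where $Y'$ and $Y''$ are cycles of the two summands. We use Seymour's theorem [23] in the form given by Dinitz and Kortsarz [5]; see also [11, Section 3].

> **Decomposition theorem.** Every regular matroid is described by a tree whose nodes are matroids. Each node is graphic, cographic, or obtained from $R_{10}$ by deleting elements and adding parallel elements. Only adjacent nodes can share elements, and their intersection is empty, a single element, or a three-element circuit of both. The matroid is obtained by taking sums along all tree edges, in any order.

About $R_{10}$ we need only that it has ten elements, no loops and no three-element circuit.

### 6.3 Proof of Theorem 1

Let $a_e$ be the columns of $A$, and write $A_Xy=\sum_{e\in X}y_ea_e$. For disjoint column sets $X',X''$, let $\kappa(X',X'')$ be the dimension of the intersection of their spans. Put $\Gamma=(2mU+1)^2$. We use the following observation twice.

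$(*)$ If $\kappa(X',X'')\le2$, then among vertices $y$ with a given value of $A_{X'\cup X''}y$, the vector $A_{X'}y$ takes at most $\Gamma$ values.

Indeed, these values lie in an affine space of dimension at most 2. So they are determined by at most two coordinates, each an integer of absolute value at most $mU$.

Steps 1 and 2 below depend only on $A$ and $L$. The vertex and the chain enter in Step 3.

**Step 1: parts.** Start with one part containing all columns. While some part has a bipartition $(X',X'')$ with $|X'|,|X''|>L$ and $\kappa(X',X'')\le2$, split it. There are at most $m/L$ splits.

By $(*)$, the tuple $(A_Xy)_X$, indexed by the final parts, takes at most $\Gamma^{m/L}$ values on vertices. If $x$ and $y$ have the same tuple, then the restriction of $y-x$ to each part lies in $\ker A$.

**Step 2: groups.** Let $X$ be a part with $|X|>40L$, and let $M$ be its column matroid. Each edge of a decomposition tree for $M$ induces a bipartition of $X$ with $\kappa\le2$. So one side has at most $L$ elements. Direct the tree edge away from that side, and let $M_0$ be a sink.

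Summing the nodes in the $i$-th branch at $M_0$ gives a matroid $N_i$ on $X_i\cup T_i$. Here $X_i\subseteq X$ has at most $L$ elements, and $T_i$ is shared with $M_0$. Treat each element of $X$ that lies in $M_0$ as a further branch: $X_i$ consists of this element, $T_i$ consists of a copy replacing it in $M_0$, and $N_i$ is a two-element circuit.

The sets $X_i$, called *groups*, partition $X$ and satisfy $\kappa(X_i,X\setminus X_i)\le2$. The sets $T_i$ partition the ground set of $M_0$. By the definition of a sum:

$(**)$ A set $Y\subseteq X$ is a cycle of $M$ if and only if there is a cycle $Y_0$ of $M_0$ such that $(Y\cap X_i)\cup(Y_0\cap T_i)$ is a cycle of $N_i$ for every $i$.

We claim that $M_0$ is graphic or cographic. Otherwise it comes from $R_{10}$, and every $|T_i|\le1$. Sort the groups into ten classes according to the parallel class of $T_i$, placing those with $T_i=\emptyset$ arbitrarily. Any union of groups from one class is separated from the rest of $X$ with $\kappa\le1$. Some class covers more than $4L$ elements, so it contains such a union of size in $(L,2L]$. Then Step 1 would have split $X$, a contradiction.

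We can now define the patterns. A pattern prescribes the tuple $(A_Xy)_X$, together with the values $A_{X_i}y$ for at most $q=O((m/L)\log m)$ nonempty groups. By $(*)$, the number $R$ of patterns satisfies
$$R\le\Gamma^{m/L}(m\Gamma+1)^q,\qquad\log R=O\big((m/L)\log m\log(mU)\big).\tag{3}$$

**Step 3: reducing the groups.** Fix a vertex $x$ and a chain of faces containing it. For a face $Q$, let $J_Q$ be the set of coordinates at which neither bound is tight on all of $Q$. Then
$$\operatorname{lin}Q=\{g\in\ker A:\operatorname{supp}g\subseteq J_Q\}.$$
Order the columns so that $J_Q$ is an initial segment for every face $Q$ of the chain.

Consider a part $X$ with $|X|>40L$. Let $I_i$ be the basis of $X_i$ chosen greedily in this order. For $e\in X_i\setminus I_i$, let $c_e\in\ker A$ be its fundamental circuit vector, normalized by $c_e(e)=1$. This vector is $L$-short, and $e$ is the last element of its support.

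Let $W$ be the space of kernel vectors supported on $\bigcup_iI_i$, and let $W_i$ be its projection to $I_i$. Take the reduced echelon basis $(h_e)_{e\in E'_i}$ of $W_i$ with respect to last nonzero coordinates. Thus $e$ is the last element of $\operatorname{supp}h_e$, we have $h_e(e)=1$, and $h_e$ vanishes on $E'_i\setminus\{e\}$. Each $h_e$ has minimal support, so it is a $\{0,\pm1\}$-vector by (R1).

Put $E'=\bigcup_iE'_i$. Every $z\in W$ satisfies $z=\sum_{e\in E'}z_eh_e$. So projection to $E'$ is an isomorphism from $W$ onto a regular subspace $V'$. Its inverse, the *lift*, is given by the same formula.

Give each $e\in E'_i$ the weight $|X_i|$. If a $\{0,\pm1\}$-vector has support of weight $D$, its lift is $D$-short. If a vector is supported on an initial segment, so is its lift.

**Step 4: $M(V')$ is graphic or cographic.** Write $\bar h_e=\operatorname{supp}h_e$. For $e\in E'_i$, (R2) shows that $\bar h_e$ is the intersection of $X_i$ with a cycle of $M$. By $(**)$, some subset of $T_i$ completes it to a cycle of $N_i$. We may assume that this subset has at most one element, because a three-element $T_i$ is itself a cycle of $N_i$.

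Every cycle of $N_i$ inside $X_i$ is a cycle of $M$, and $I_i$ is independent. This has three consequences:

- The completing subset is nonempty. Call its element $\tau(e)$.
- The element $\tau(e)$ is not a loop of $N_i$.
- The map $\tau$ is injective. Otherwise some $\bar h_e+\bar h_{e'}$ would be a nonempty cycle in $I_i$.

In particular, $|E'_i|\le3$, so $E'$ has total weight at most $3|X|$.

Let $\Omega$ consist of those elements of the sets $T_i$ that are loops of the corresponding $N_i$. By (R2), a set $S\subseteq E'$ is a cycle of $M(V')$ exactly when $\sum_{e\in S}\bar h_e$ is a cycle of $M$. By $(**)$, this holds exactly when there is a cycle $Y_0$ of $M_0$ such that
$$(Y_0+\tau(S))\cap T_i\text{ is a cycle of }N_i\text{ for every }i.$$

By adding three-element sets $T_i$ to $Y_0$, we may assume that each of these intersections has at most one element. So the condition says that some cycle $Y_0$ of $M_0$ satisfies $Y_0+\tau(S)\subseteq\Omega$. Equivalently, $\tau(S)$ is a cycle of $M_0/\Omega$. Thus $M(V')$ is isomorphic to a minor of $M_0$, and hence is graphic or cographic.

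**Step 5: the scheme.** By (R3), Lemma 6 applies to $V'$ with $N=3|X|$. Pin every group that contains an element of the resulting set $Z$. Over all parts, this pins $O((m/L)\log m)$ groups. Choose the pattern that prescribes the tuple of $x$ and its values $A_{X_i}x$ on the pinned groups.

Let $y$ lie in this pattern and in a face $Q$ of the chain. Let $g$ be the restriction of $y-x$ to a part $X$. Then $g\in\ker A$, and $g$ is supported on $J_Q$.

If $|X|\le40L$, expand $g$ in the fundamental circuits of a basis of $X\cap J_Q$. These are $40L$-short, and the coefficients are coordinates of $g$.

Otherwise, put
$$\tilde g=g-\sum_i\sum_{e\in X_i\setminus I_i}g_ec_e.$$
Each $c_e$ with $g_e\ne0$ is supported on $J_Q$. So $\tilde g$ lies in $W$, is supported on $J_Q$, and satisfies $\|\tilde g\|_1\le m\|g\|_1$.

For a pinned group, $A_{X_i}\tilde g=A_{X_i}g=0$. Since $I_i$ is independent, $\tilde g$ vanishes on that group. The projection of $\tilde g$ to $E'$ is therefore supported on $J_Q\setminus Z$. Decompose it by Lemma 6 and lift the terms.

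Summing over parts, $y-x$ is $(D,B)$-generated in $\operatorname{lin}Q$, with $D=O(L\log m)$ and $B=m^{O(1)}U$.

**Step 6: choosing $L$.** Lemma 4 and (3) give
$$\log\sigma_k(P)=O\Big(\frac mL\log m\log(mU)+kL\log^2m+k\log U\Big).$$
If $k\log(mU)\le m$, take
$$L=\left\lceil\sqrt{\frac{m\log(mU)}{k\log m}}\right\rceil.$$
All three terms are then within the claimed bound. If $k\log(mU)>m$, the claim follows because $P$ has at most $3^m$ vertices. ∎

## 7. Consequences and open questions

We return to the right-hand-side problems of [19].

**Corollary 7.** Let $A$ be totally unimodular, with $m$ rows and columns in total. Let $c\ne0$ be integral, and let $b,r$ be arbitrary real vectors. On any interval where it is finite, the curve
$$F^*(\lambda)=\min\{c\cdot x:Ax\ge b+\lambda r,\ x\ge0\}$$
has at most $2^{O(\sqrt{m\log(m\|c\|_1)}\log^{3/2}m)}$ breakpoints. Some instances with 0/1 costs have $2^{\Omega(\sqrt m)}$ breakpoints.

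*Proof.* By duality, $F^*(\lambda)$ is the maximum of $(b+\lambda r)\cdot y$ subject to $A^{\mathsf T}y+s=c$ and $y,s\ge0$. By total unimodularity, every basic solution has entries at most $\|c\|_1$. So we may impose this upper bound and apply Theorem 1. For the lower bound, dualize the example in Theorem 3. ∎

**Corollary 8.** Suppose the capacities of a digraph with $m$ arcs are affine in $k$ parameters. On the region where they are nonnegative, the minimum $s$–$t$ cut value has at most $2^{O(\sqrt{km}\log m)}$ pieces.

*Proof.* The cut value is the minimum of $\sum_{uv}c_{uv}(\lambda)(p_u-y_{uv})$ over 0/1-vectors satisfying $y_{uv}\le p_u$, $y_{uv}\le p_v$, $p_s=1$ and $p_t=0$. These vectors are the vertices of a face of a closure polytope with $O(m)$ nodes. Passing to a face cannot increase $\sigma_k$, since a large constant penalty enforces the face at any finite set of parameter values. Apply Theorem 3. ∎

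For one parameter and rational data, the Eisner–Severance method [8] finds all breakpoints using a number of optimizations linear in their count. So the curves in Theorems 1–3 can be computed exactly within the stated bounds, times a polynomial in the input size. In Corollary 7, linear interpolation between optimal solutions at consecutive breakpoints gives an optimal solution for every intermediate $\lambda$.

Two questions remain open. The first is to determine the logarithmic factors in Theorems 1 and 3. The second is to close the gap between $n^{\Omega(\log n)}$ and $2^{\tilde O(\sqrt n)}$ for matchings. The lower bound in Theorem 3 shows that reducing the exponent $1/2$ would require a property of matchings that closures do not share.

## References

1. B. Awerbuch. Complexity of network synchronization. *J. ACM* 32 (1985).
2. B. Awerbuch, Y. Azar, Y. Bartal. On-line generalized Steiner problem. *Theoret. Comput. Sci.* 324 (2004).
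3. P. J. Carstensen. Complexity of some parametric integer and network programming problems. *Math. Programming* 26 (1983).
4. P. J. Carstensen. *The complexity of some problems in parametric linear and combinatorial programming.* PhD thesis, University of Michigan, 1983.
5. M. Dinitz, G. Kortsarz. Matroid secretary for regular and decomposable matroids. *SIAM J. Comput.* 43 (2014).
6. Y. Disser, M. Skutella. The simplex algorithm is NP-mighty. *SODA* 2015.
7. J. Edmonds, L. Lovász, W. R. Pulleyblank. Brick decompositions and the matching rank of graphs. *Combinatorica* 2 (1982).
8. M. J. Eisner, D. G. Severance. Mathematical techniques for efficient record segmentation in large shared databases. *J. ACM* 23 (1976).
9. D. Eppstein. The parametric closure problem. arXiv:1504.04073.
10. S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. *STOC* 2016.
11. F. V. Fomin, P. A. Golovach, D. Lokshtanov, S. Saurabh. Spanning circuits in regular matroids. arXiv:1607.05516.
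12. D. Gusfield. *Sensitivity analysis for combinatorial optimization.* Memorandum UCB/ERL M80/22, Berkeley, 1980.
13. P. Hrubeš, A. Yehudayoff. Shadows of Newton polytopes. *Israel J. Math.* 256 (2023).
14. D. M. Kane, S. Lovett, S. Moran. Near-optimal linear decision trees for k-SUM and related problems. *J. ACM* 66 (2019).
15. U. Kortenkamp, J. Richter-Gebert, A. Sarangarajan, G. M. Ziegler. Extremal properties of 0/1-polytopes. *Discrete Comput. Geom.* 17 (1997).
16. K. Mulmuley. Lower bounds in a parallel model without bit operations. *SIAM J. Comput.* 28 (1999).
17. K. Mulmuley, P. Shah. A lower bound for the shortest path problem. *J. Comput. System Sci.* 63 (2001).
18. K. G. Murty. Computational complexity of parametric linear programming. *Math. Programming* 19 (1980).
19. L. Nemesch, S. Ruzika, C. Thielen, A. Wittmann. Approximation algorithms for right-hand-side parametric linear programming problems. arXiv:2611.09378.
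20. L. Nemesch, S. Ruzika, C. Thielen, A. Wittmann. A survey of exact and approximation algorithms for linear-parametric optimization problems. arXiv:2501.11544.
21. J. Oxley. *Matroid Theory*, 2nd ed. Oxford University Press, 2011.
22. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.
23. P. D. Seymour. Decomposition of regular matroids. *J. Combin. Theory Ser. B* 28 (1980).
24. O. Svensson, J. Tarnawski. The matching problem in general graphs is in quasi-NC. *FOCS* 2017.
25. N. Zadeh. A bad network problem for the simplex method and other minimum cost flow algorithms. *Math. Programming* 5 (1973).
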